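# Demailly–Kollár continuity on varying singular spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Darvas and Zhang proved the Demailly–Kollár continuity theorem on a fixed klt pair. We prove it when the space varies as well, for arbitrary converging normal spaces and volume forms whose Ricci curvature is bounded below on the regular locus. No flatness, properness or $\mathbb Q$-Gorenstein hypothesis is needed. The proof rests on a reverse Chebyshev inequality with an optimal threshold and with constants independent of the space. We deduce a universal modulus of continuity, and uniform Moser–Trudinger inequalities with optimal exponents in degenerating Kähler families.

## 1. Introduction

### 1.1. Previous results

Demailly and Kollár [DK] proved the following on a complex manifold. If plurisubharmonic (psh) functions $u_j$ converge to $u$ in $L^1_{\rm loc}$, then $e^{-cu_j}\to e^{-cu}$ in $L^1_{\rm loc}$ for $c$ below the integrability exponent of $u$. To our knowledge, the strongest extensions are these.

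* **A fixed singular space.** Darvas and Zhang [DZ26, Theorem 1.1] proved the theorem for an adapted measure on a fixed analytic klt pair $(X,\Delta)$ with $\Delta\ge0$. They deduced that the analytic and divisorial $\alpha$- and $\delta$-invariants agree.
* **Families.** Pan and Trusiani [PT, Proposition D] proved convergence of $\int e^{-cu_j}d\mu_{t_j}$ in proper $\mathbb Q$-Gorenstein Kähler families over a disc with klt central fibre. They require $u_j$ and $u$ to have full Monge–Ampère mass, which excludes logarithmic poles. Uniform integrability in families with a small exponent was proved in [DGG].
* **Effective results on domains in $\mathbb C^n$.** Effective openness and stability of multiplier ideals were proved by Guan–Zhou [GZ], Hiep [Hi] and Guan–Li–Zhou [GLZ]. Guan [Gu] found the sharp lower bound for the volumes of sublevel sets of a non-integrable psh weight.

### 1.2. Definitions

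Throughout, $n\ge1$, $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $d\Lambda$ is Lebesgue measure.

A *volume form* on a reduced complex space $X$ of pure dimension $n$ is a measure $\mu$ that does not charge $X_{\rm sing}$ and equals $e^{-\varphi}d\Lambda$ in the charts of $X_{\rm reg}$, with $\varphi\in L^1_{\rm loc}$ quasi-psh. Its Ricci current is $\operatorname{Ric}\mu=dd^c\varphi$ on $X_{\rm reg}$. We assume nothing along $X_{\rm sing}$, and $\mu$ need not be locally finite. If $X\subset\mathbb C^N$, then $dV=dV_X$ denotes the Euclidean volume on $X$, and $|A|=\int_A dV$.

Let $\mathcal Z$ be a complex space, with a fixed cover by local embeddings in open subsets of spaces $\mathbb C^N$. Let $X_j,X\subset\mathcal Z$ be closed reduced analytic subsets of pure dimension $n$. We write $X_j\to X$ if the integration currents converge weakly in these embeddings.

In that case every point of $X_{\rm reg}$ has a chart $\gamma$ which is a locally uniform limit of charts $\gamma_j$ of $X_{j,\rm reg}$ (Lemma 4). We use the following terminology.

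* For functions, $u_j\to u$ means that $u_j\circ\gamma_j\to u\circ\gamma$ in $L^1_{\rm loc}$.
* For volume forms, $\mu_j\to\mu$ means that the weights $\varphi_j$ of $\gamma_j^*\mu_j$ converge in $L^1_{\rm loc}$ to the weight of $\gamma^*\mu$.
* The $\mu_j$ have *Ricci curvature bounded below* if, locally on $\mathcal Z$, $\operatorname{Ric}\mu_j\ge -C\,dd^c|z|^2$ with $C$ independent of $j$.

The choice of charts is irrelevant, because the transition maps converge with their derivatives. In a family, this is the convergence used in [PT].

### 1.3. New results

**Theorem A.** *Let $X_j\to X$ with every $X_j$ normal. Let $\mu_j\to\mu$ be volume forms with Ricci curvature bounded below. Let $\mathcal G\subset\mathcal Z$ be the open set of points near which $\mu$ has finite mass. Locally write $\mu_j=\rho_j\,dV_{X_j}$.*

1. *Every $x\in \mathcal G$ has a neighbourhood $W$ such that, for some $p>1$,*
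$$\limsup_{j\to\infty}\int_{X_j\cap W}\rho_j^{\,p}\,dV<\infty .$$
2. *For all $\chi\in C_c(\mathcal G)$, $\int\chi\,d\mu_j\to\int\chi\,d\mu$. If $X_j=X$ for all $j$, then $\mu_j\to\mu$ in total variation on compact subsets of $\mathcal G$.*
3. *Let $x\in X$ be any point, and let $f\in\mathcal O_{\mathcal Z,x}$ be such that $|f|^2\mu$ is finite near $x$. Then $x$ has a neighbourhood $W$ with the following property. For every $\varepsilon>0$ there are $p>1$, $C<\infty$ and, for all large $j$, functions $F_j\in\mathcal O(X_j\cap W)$ with*
$$\sup_{X_j\cap W}|F_j-f|\le\varepsilon,\qquad \int_{X_j\cap W}|F_j|^2\rho_j^{\,p}\,dV\le C .$$

Part 3 is a stability statement for multiplier ideals, and it also applies to limits that are not klt.

Here is the main special case. Let $\Pi:\mathcal X\to S$ be a flat morphism, not necessarily proper, from a normal complex space to a complex manifold. Assume its fibres $X_t$ are normal of pure dimension $n$. Let $\Delta\geq0$ be an $\mathbb R$-divisor whose support contains no component of a fibre, with $K_{\mathcal X/S}+\Delta$ being $\mathbb R$-Cartier. A smooth metric on $K_{\mathcal X/S}+\Delta$ defines adapted measures $\mu_t$ on the fibres.

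**Corollary 1.** *Let $t_j\to0$ in $S$, and let $u_j\in\operatorname{PSH}(X_{t_j})$ converge to $u\in\operatorname{PSH}(X_0)$. For compact $K\subset X_0$, let $c_K(u)$ be the supremum of the $c>0$ such that $e^{-cu}$ is $\mu_0$-integrable near $K$.*

*If $\lambda>0$ and $e^{-\lambda u}$ is $\mu_0$-integrable near $K$, then $\lambda<c_K(u)$. For every $0<c<c_K(u)$ there is a neighbourhood $W$ of $K$ in $\mathcal X$ on which the measures $e^{-cu_j}\mu_{t_j}$ have uniformly bounded mass for large $j$, and*
$$e^{-cu_j}\mu_{t_j}\longrightarrow e^{-cu}\mu_0\quad\text{weakly on }W .$$
*If $S$ is a point, then $e^{-cu_j}\to e^{-cu}$ in $L^1(W,\mu_0)$. The same statements hold for $\omega$-psh functions, where $\omega$ is a fixed smooth form on $\mathcal X$.*

The case where $S$ is a point is the main theorem of [DZ26]. For proper families, the corollary removes the full mass hypothesis from the result of [PT] on adapted measures.

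Theorem A comes from an estimate that does not depend on the singularities. For $\Omega\subset\mathbb C^N$ and $r>0$, put
$$\Omega_r=\{x: B(x,r)\subset\Omega\},\qquad b_r=\pi^nr^{2n}/n! .$$

**Theorem B (reverse Chebyshev inequality).** *Let $\Omega\subset\mathbb C^N$ be pseudoconvex, and let $X\subset\Omega$ be a closed normal analytic subset of pure dimension $n$. Let $\mu=\rho\,dV_X$ be a volume form with $\operatorname{Ric}\mu\ge0$ and $\rho\ge1$. Let $p\ge1$, $T>1$, $r>0$, and suppose that*
$$\vartheta:=T^p\,|\{\rho>T\}|\,/\,b_r<1 .$$
*Then*
$$\int_{\Omega_r\cap\{\rho>T\}}\rho^p\,dV\;\le\;\frac{2+p\log T}{(1-\sqrt\vartheta)^2}\;T^p\,|\{\rho>T\}| .$$
*The threshold $1$ for $\vartheta$ and the order $\log T$ of the constant are optimal.*

Locally, the condition $\rho\ge1$ is only a normalization; see (F1) below. For $X=\Omega\subset\mathbb C^n$, the qualitative fact that $\vartheta<1$ forces local integrability follows from [Gu].

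Theorem B makes the continuity theorem of [DZ26] effective, with a modulus that depends only on the mass.

**Corollary 2.** *Let $\rho$ and $\tilde\rho$ be two densities on $X$ as in Theorem B. Suppose that*
$$m:=\frac1{b_r}\int_X\rho\,dV<\infty,\qquad \varepsilon:=\frac1{b_r}\int_X|\log\tilde\rho-\log\rho|\,dV\le \frac{e^{-60m}}{60}.$$
*Then, with a constant $C(m)$ depending only on $m$,*
$$\frac1{b_r}\int_{X\cap\Omega_r}|\tilde\rho-\rho|\,dV\le C(m)\,\varepsilon^{1/(60m+2)} .$$

For the global application, let $X_j\to X$ and $\mu_j\to\mu$ be as in Theorem A, and assume the following.

* $X_j$ and $X$ are connected compact normal Kähler spaces in a fixed compact subset of $\mathcal Z$.
* $\mu=e^{-\psi}\mu_\Delta$ has finite mass, where $\mu_\Delta$ is adapted to a klt pair $(X,\Delta)$ with $\Delta\ge0$, and $\psi$ is quasi-psh.
* $\theta_j,\theta$ are smooth closed $(1,1)$-forms on $X_j,X$ with big classes, of volumes $V_j,V$. In local embeddings they are restrictions of $dd^ch_j$ and $dd^ch$, where $h_j\to h$ smoothly.

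For a prime divisor $E$ on a smooth Kähler model $\pi:Y\to X$, let $\nu(\cdot,E)$ be the generic Lelong number, normalized by $\nu(\log|z_1|^2,\{z_1=0\})=1$. As in [DZ26], set
$$A(E)=A_{X,\Delta}(E)-\nu(\psi,E),\qquad S(E)=\frac1V\int_0^\infty\operatorname{vol}(\pi^*\theta-xE)\,dx,$$
$$\alpha=\inf_E\frac{A(E)}{\sup_{u\in \operatorname{PSH}(X,\theta)}\nu(u,E)},\qquad \delta=\inf_E\frac{A(E)}{S(E)} .$$
Let $I$ denote the Monge–Ampère energy, normalized so that $I(u+c)=I(u)+c$. Put $\beta=\liminf V_j/V$.

**Theorem C.** *We have $\limsup V_j\le V$, and $\beta=1$ if all the classes are nef. Moreover:*

1. *If $0<\lambda<\alpha$, there is $C$ such that for all large $j$ and all $u\in\operatorname{PSH}(X_j,\theta_j)$,*
$$\int_{X_j}e^{-\lambda(u-\sup u)}d\mu_j\le C .$$
2. *If $0<\lambda<\beta\delta$, there is $C$ such that for all large $j$ and all $u\in\mathcal E^1(X_j,\theta_j)$,*
$$\int_{X_j}e^{-\lambda(u-I(u))}d\mu_j\le C .$$

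By [DZ26, Theorems 1.2 and 1.3], the thresholds $\alpha$ and $\delta$ are optimal already for constant sequences. If the $\mu_j$ are also twisted adapted measures, those theorems and Theorem C give
$$\liminf\alpha_j\ge\alpha,\qquad \liminf\delta_j\ge\beta\delta$$
for the invariants of $(X_j,\mu_j,\theta_j)$.

For projective families with ample polarizations, Blum and Liu [BL] proved lower semicontinuity of $\alpha$ and $\delta$ in the Zariski topology. Theorem C concerns the Euclidean topology, but it allows transcendental and big classes and gives uniform constants. A uniform Moser–Trudinger inequality was known with some exponent greater than $1$, for Fano families whose central fibre is Kähler–Einstein with discrete automorphism group [PT, Proposition 5.6].

### 1.4. Method

Complex submanifolds of $\mathbb C^N$ have nonpositive Ricci curvature. Hence $\operatorname{Ric}\mu\ge0$ makes $-\log\rho$ psh, and this one function records the singularities of both the measure and the space. We solve a $\bar\partial$-problem with weights depending on $\log\rho$. The space then enters only through the mean value inequality, whose constant is universal.

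In $\mathbb C^n$, the use of $L^2$ estimates on sublevel sets to prove semicontinuity is due to [GZ, GLZ]. We twist Hörmander's estimate by the device of Berndtsson–Charpentier [BC], with optimized weights in the spirit of Błocki [Bl]. The importance of the bound $dV_X\le C\mu$ was pointed out in [DZ26]. Our proofs of Theorems A and B do not use resolution of singularities, Ohsawa–Takegoshi extension, strong openness or the smooth Demailly–Kollár theorem.

## 2. Three standard facts

Let $X$ be a closed analytic subset of pure dimension $n$ in an open set $\Omega\subset\mathbb C^N$.

**(F1) The density.** In a chart of $X_{\rm reg}$ we have $dV=e^g d\Lambda$, where $g=\log\sum_I|J_I|^2$ and the $J_I$ are the $n\times n$ minors of the Jacobian of the inclusion. Thus $g$ is smooth and psh. If $\mu=\rho\,dV=e^{-\varphi}d\Lambda$ has $\operatorname{Ric}\mu\geq0$, then $-\log\rho=\varphi+g$ is psh, and
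$$\operatorname{Ric}(\rho^p\,dV)=dd^c\big(p\varphi+(p-1)g\big)\ge0\qquad(p\ge1).$$
If $X$ is normal, psh functions on $X_{\rm reg}$ extend to psh functions on $X$ [GR, FN]. In particular, $\rho$ is then locally bounded below on $X$ by a positive constant.

**(F2) Mean value inequality.** If $F\in\mathcal O(X)$ and $x\in X\cap\Omega_r$, then
$$|F(x)|^2\le b_r^{-1}\int_{X\cap B(x,r)}|F|^2dV .$$
Indeed, the positive current $|F|^2[X]$ satisfies $dd^c(|F|^2[X])\ge0$. So the right side is nondecreasing in $r$, by the monotonicity formula [Sk]. At a regular point it tends to $|F(x)|^2$ as $r\to0$. Singular points follow by continuity. The case $F=1$ is Lelong's volume bound.

**(F3) Hörmander's estimate** [De, Theorem VIII.6.1, applied to $-K_D$]. Let $D$ be a Stein manifold with a smooth positive volume form $\nu$. Suppose that
$$\operatorname{Ric}\nu\ge a\,\tfrac{i}{2\pi}\,\partial s\wedge\bar\partial s$$
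for smooth real functions $s$ and $a>0$. If $G$ is locally Lipschitz and $\bar\partial G=H\,\bar\partial s$, then there is $P\in\mathcal O(D)$ with
$$\int_D|G-P|^2d\nu\le\int_D a^{-1}|H|^2d\nu .$$

## 3. The universal estimate

**Proposition 3.** *Let $X$ and $\rho$ be as in Theorem B. Let $T>1$ and $f\in\mathcal O(X)$, with $\int_{\{\rho>T\}}|f|^2dV<\infty$. Then there is $F\in\mathcal O(X)$ such that*
$$\int_X|F-f|^2dV+\frac1{2+\log T}\int_{\{\rho>T\}}|F|^2\rho\,dV\;\le\;T\int_{\{\rho>T\}}|f|^2dV. \tag{1}$$

*Proof.* Put $t=\log T$. We may treat each component separately, so assume $X$ is connected. Then $X_{\rm reg}$ is connected. If $\rho=1$ at some regular point, then $\rho\equiv1$ by the maximum principle, and we take $F=f$. So assume $\rho>1$ on $X_{\rm reg}$.

**Step 1: regularization.** Since $X$ is Stein, there is a nonzero $h\in\mathcal O(X)$ vanishing on $X_{\rm sing}$. The manifold $Y_0=X\setminus\{h=0\}$ is connected and Stein. Some coordinate projection $Y_0\to\mathbb C^n$ has generic rank $n$. Removing its critical divisor leaves a Stein manifold $Y$ on which the projection is locally biholomorphic. In these coordinates, $\mu=e^{-\varphi}d\Lambda$ and $dV=e^gd\Lambda$, where $\varphi$ and $g$ are psh functions on all of $Y$.

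Exhaust $Y$ by increasing Stein open sets $D_k\Subset Y$. Convolution in these coordinates gives smooth psh functions $\varphi_k\ge\varphi$ near $\overline{D_k}$, converging pointwise to $\varphi$. Since $\varphi+g<0$, Dini's argument lets us arrange that $s_k:=-\varphi_k-g>0$ on $\overline{D_k}$. By adding small positive constants to the $\varphi_k$, we also arrange that $\{s_k=t\}$ has measure zero. Thus
$$0<s_k\le\log\rho,\qquad s_k\to\log\rho,\qquad -s_k\text{ is psh},\qquad \operatorname{Ric}(e^{s_k}dV)\ge0 .$$
In Steps 2 and 3 we fix $k$ and write $D=D_k$, $s=s_k$ and $\nu=e^sdV$. The values of $s$ on $D$ lie in a compact subinterval of $(0,\infty)$.

**Step 2: a twisted estimate.** Define functions of $s>0$ by
$$w=1-e^{-s},\qquad \eta=\begin{cases}s-1+e^{-s},& s\le t,\\ t-(T-1)e^{-s},& s\ge t.\end{cases}$$
The values and first derivatives of the two formulas agree at $t$. So $\eta$ is $C^{1,1}$, with $\eta>0$ and $\eta'>0$. For $s\ne t$ put
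$$Q=\eta'^2-\eta\eta'',\qquad R=w\eta'-w'\eta .$$
Then $Q=1-(1+s)e^{-s}>0$ for $s<t$, and $Q=t(T-1)e^{-s}>0$ for $s>t$. Hence $\Phi=-\log\eta$ is decreasing and convex, with $\Phi''=Q/\eta^2$.

We now regard these as functions on $D$. Let $F$ be the orthogonal projection of $\eta'f/w$ onto the holomorphic functions in $L^2(D,w\nu)$. Put
$$G=\frac{\eta'f-wF}{\eta}.$$
The weights $w$ and $\eta$ are bounded above and below by positive constants. By construction, $G$ is orthogonal to the holomorphic functions in $L^2(D,\eta\nu)$. Also,
$$\bar\partial G=-\frac{Qf-RF}{\eta^2}\,\bar\partial s\quad\text{almost everywhere.}$$

Let $\Phi_\epsilon$ be a mollification of $\Phi$. Since $\Phi_\epsilon'\le0$ and $-s$ is psh,
$$\operatorname{Ric}\big(e^{-\Phi_\epsilon(s)}\nu\big)\ge\Phi_\epsilon''(s)\,\tfrac i{2\pi}\,\partial s\wedge\bar\partial s .$$
On the range of $s$, the functions $\Phi_\epsilon$ converge uniformly to $\Phi$. The $\Phi''_\epsilon$ have a common positive lower bound there and converge to $\Phi''$ away from $t$. Apply (F3), use the orthogonality of $G$, and let $\epsilon\to0$. We obtain
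$$\int_D|G|^2\eta\,d\nu\le\int_D\frac{|Qf-RF|^2}{\eta^4}\,\frac{\eta^2}{Q}\,\eta\,d\nu .$$
Both sides are finite. Equivalently,
$$\int_D\mathcal Q\,d\nu\le0,\qquad\text{where}\quad \mathcal Q:=\frac1\eta\Big(|\eta'f-wF|^2-\frac{|Qf-RF|^2}{Q}\Big). \tag{2}$$

**Step 3: computing $\mathcal Q$.** Put $x=e^{-s}$. On $\{s<t\}$ we have $w=\eta'$ and $R=Q$. Hence
$$\mathcal Q=\eta''|F-f|^2=x|F-f|^2 .$$

On $\{s>t\}$ put $y=(T-1)x$ and $U=yf+xF$. Then
$$\eta=t-y,\qquad \eta'=y,\qquad Q=ty,\qquad R=y-tx,$$
so that $\eta'f-wF=U-F$ and $Qf-RF=tU-yF$. Expanding the squares gives
$$|U-F|^2-\frac{|tU-yF|^2}{ty}=(t-y)\Big(\frac{|F|^2}t-\frac{|U|^2}y\Big).$$
Therefore
$$\mathcal Q=\frac{|F|^2}t-x\,\frac{|(T-1)f+F|^2}{T-1}
=x|F-f|^2+\Big(\frac1t-\frac{Tx}{T-1}\Big)|F|^2-Tx|f|^2 .$$
Here $Tx\le1$, and $T-1\ge t+t^2/2$. So the coefficient of $|F|^2$ is at least
$$\frac1t-\frac1{t+t^2/2}=\frac1{2+t}.$$
Since $x\,d\nu=dV$, inequality (2) shows that $F_k:=F$ satisfies
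$$\int_{D_k}|F_k-f|^2dV+\frac1{2+t}\int_{D_k\cap\{s_k>t\}}|F_k|^2e^{s_k}dV\le T\int_{D_k\cap\{s_k>t\}}|f|^2dV .$$

**Step 4: the limit.** The right side is at most $T\int_{\{\rho>T\}}|f|^2dV$, because $s_k\le\log\rho$. Thus a subsequence of $(F_k)$ converges locally uniformly to some $F\in\mathcal O(Y)$. Fatou's lemma gives (1), since $X\setminus Y$ has measure zero.

Locally square integrable holomorphic functions on a manifold extend across proper analytic subsets. So $F$ extends to $Y_0$, and then to $X_{\rm reg}$. By normality it extends to $X$. ∎

**Proof of Theorem B.** By (F1) we may apply Proposition 3 to the density $\rho^p$, the level $T^p$ and $f=1$. The first term of (1), together with (F2), gives $|F-1|^2\le\vartheta$ on $X\cap\Omega_r$. Thus $|F|\ge1-\sqrt\vartheta$ there, and the second term of (1) gives the inequality.

For optimality, take $X=\Omega=B(0,1)\subset\mathbb C^n$, $p=1$ and $\rho=|z|^{-2na}$. Then $\vartheta=T^{1-1/a}r^{-2n}$.

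For $a=1$ and $r<1$, the integral is infinite, while $\vartheta\to1$ as $r\to1$. So the threshold cannot be raised.

For $0<a<1$ and $r=1/2$, choose $T$ so that $\vartheta=1/4$. Then $\{\rho>T\}\subset\Omega_r$, and
$$\frac{\int_{\{\rho>T\}}\rho\,dV}{T|\{\rho>T\}|}=\frac1{1-a},\qquad \log T=\frac{a}{1-a}(n+1)\log4 .$$
Letting $a\to1$ shows that the factor $\log T$ is needed. ∎

**Proof of Corollary 2.** Put $L=60m$ and $p=1+1/(L+1)$. We have $\int_0^L e^a|\{\rho>e^a\}|\,da\le mb_r$. So there is $a\in[0,L]$ with $e^a|\{\rho>e^a\}|\le b_r/60$.

Take $T=e^{a+1}$, so that $T^p\le e^{a+2}$. Since
$$\{\tilde\rho>T\}\subset\{\rho>e^a\}\cup\{|\log\tilde\rho-\log\rho|>1\},$$
we get
$$T^p|\{\tilde\rho>T\}|/b_r\le e^2/60+e^{L+2}\varepsilon\le e^2/30<1/4 .$$
Theorem B and the bound $|X|\le mb_r$ give
$$\int_{X\cap\Omega_r}\tilde\rho^{\,p}dV\le(me^{L+2}+L+4)\,b_r .$$
The same bound holds for $\rho$. Finally,
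$$|\tilde\rho-\rho|\le\min(1,|\log\tilde\rho-\log\rho|)\,\max(\rho,\tilde\rho).$$
Hölder's inequality with the conjugate exponents $L+2$ and $p$ finishes the proof. ∎

## 4. Varying the space

**Lemma 4.** *Let $X_j\to X$ in an open set $\Omega\subset\mathbb C^N$.*

(a) *$dV_{X_j}\to dV_X$ weakly. A compact subset of $\Omega$ disjoint from $X$ is disjoint from $X_j$ for large $j$.*

(b) *Every point of $X_{\rm reg}$ has a polydisc neighbourhood $P'\times P''$, in suitable linear coordinates, in which $X$ and the $X_j$ with $j$ large are holomorphic graphs over $P'\subset\mathbb C^n$. Their parametrizations satisfy $\gamma_j\to\gamma$ locally uniformly.*

(c) *For every $x\in\Omega$ there are a neighbourhood $U$ of $x$ and a compact set $L\subset\Omega\setminus X_{\rm sing}$ such that*
$$\sup_{X_j\cap U}v\le\sup_{X_j\cap L}v\qquad\text{for all }j\text{ and all }v\in\operatorname{PSH}(X_j).$$

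(d) *Let $v_j,v$ be uniformly bounded measurable functions on $X_j,X$. Suppose that $v_j\circ\gamma_j\to v\circ\gamma$ locally in measure in the charts of (b). Then $\int\chi v_j\,dV_{X_j}\to\int\chi v\,dV_X$ for all $\chi\in C_c(\Omega)$.*

*Proof.* (a) The first claim follows by wedging the currents with the $n$th power of the Euclidean Kähler form. The second follows from the first and Lelong's bound in (F2).

(b) Choose the polydisc so that $X$ is a graph over $\overline{P'}$ and misses $\overline{P'}\times\partial P''$. By (a), for large $j$ the projection $X_j\cap(P'\times P'')\to P'$ is proper. It is therefore a branched cover of some degree $d_j\ge0$. Testing the currents against the pullback of a compactly supported top-degree form on $P'$, cut off near $\partial P''$, gives $d_j\to1$. A cover of degree one is a holomorphic graph, by Riemann's extension theorem. The graphs converge by (a).

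(c) We have $\dim X_{\rm sing}\le n-1$. So there are an affine map $\ell:\mathbb C^N\to\mathbb C^{n-1}$ with $\ell(x)=0$, and a ball $B\Subset\Omega$ centred at $x$, such that $X_{\rm sing}\cap\ell^{-1}(0)\cap\overline B\subset\{x\}$. For small $\epsilon$, the compact set $L=\partial B\cap\{|\ell|\le\epsilon\}$ misses $X_{\rm sing}$.

Put $U=B\cap\{|\ell|<\epsilon\}$. If $y\in X_j\cap U$, the analytic set $X_j\cap\ell^{-1}(\ell(y))$ has no isolated points. The maximum principle on its intersection with $\overline B$ gives $v(y)\le\sup_{X_j\cap L}v$.

(d) Given $\epsilon>0$, choose $\zeta\in C_c(\Omega)$ with $0\le\zeta\le1$, equal to $1$ near $X_{\rm sing}\cap\operatorname{supp}\chi$, and with $\int\zeta\,dV_X<\epsilon$. By (a), $\int\zeta\,dV_{X_j}<\epsilon$ for large $j$. For the test function $(1-\zeta)\chi$, the claim follows from (a), (b), a partition of unity and bounded convergence. Now let $\epsilon\to0$. ∎

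**Proof of Theorem A.** We prove part 3 first, working in a local embedding around $x$.

After multiplying all the measures by $e^{-C|z|^2}$, we may assume $\operatorname{Ric}\mu_j\ge0$. By (F1), the functions $-\log\rho_j$ are psh on $X_j$. They converge to $-\log\rho$ in the graph charts, where $\mu=\rho\,dV_X$.

Psh functions that converge in $L^1_{\rm loc}$ are locally uniformly bounded above. By Lemma 4(a) and (b), the $-\log\rho_j$ with $j$ large are therefore uniformly bounded above on the compact set $L$ of Lemma 4(c). Hence they are uniformly bounded above near $x$. Multiply all the measures by one constant and choose $r$ small. We may then assume that on $B(x,3r)$:

* $\rho_j\ge1$ for large $j$;
* $f$ is holomorphic and bounded;
* $|f|^2\mu$ has finite mass.

Choose $\chi\in C_c(B(x,3r))$ with $0\le\chi\le1$ and $\chi=1$ on $B(x,2r)$. For $T>1$, let $\zeta_T:[0,\infty]\to[0,1]$ be continuous, equal to $0$ on $[0,T/2]$ and to $1$ on $[T,\infty]$. Lemma 4(d), applied to $|f|^2\zeta_T(\rho_j)$, gives
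$$\limsup_{j}\;T\int_{B(x,2r)\cap\{\rho_j>T\}}|f|^2dV_{X_j}\le T\int\chi|f|^2\zeta_T(\rho)\,dV_X\le2\int_{B(x,3r)\cap\{\rho>T/2\}}|f|^2d\mu .$$
The last expression tends to $0$ as $T\to\infty$. Fix $T$ so that it is less than $\varepsilon^2b_r/2$. Then fix $p>1$ with $T^{p-1}\le2$. For large $j$,
$$T^p\int_{B(x,2r)\cap\{\rho_j>T\}}|f|^2dV\le\varepsilon^2b_r .$$

Apply Proposition 3 on $X_j\cap B(x,2r)$, with density $\rho_j^p$ and level $T^p$, to obtain $F_j$. Put $W=B(x,r)$. By (F2), $|F_j-f|\le\varepsilon$ on $X_j\cap W$. Splitting the integral at $\rho_j=T$ gives
$$\int_{X_j\cap W}|F_j|^2\rho_j^p\,dV\le T^p(\sup|f|+\varepsilon)^2\,|X_j\cap W|+(2+p\log T)\,\varepsilon^2b_r .$$
The volumes $|X_j\cap W|$ are bounded by Lemma 4(a). This proves part 3.

For $x\in X$, part 1 is the case $f=1$, $\varepsilon=1/2$. For $x\notin X$, it follows from Lemma 4(a).

For part 2, a partition of unity reduces us to the case where $\chi$ is supported in a neighbourhood $W$ as in part 1. For each $M>0$, Lemma 4(d) gives
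$$\int\chi\min(\rho_j,M)\,dV_{X_j}\to\int\chi\min(\rho,M)\,dV_X .$$
The truncation error on $X_j$ is $O(M^{1-p})$, uniformly for large $j$. The error on $X$ tends to $0$ as $M\to\infty$, because $\mu$ is finite on $\operatorname{supp}\chi$. This proves weak convergence.

If $X_j=X$, then $\rho_j\to\rho$ locally in measure. Part 1 and Vitali's theorem give convergence in $L^1_{\rm loc}(X\cap\mathcal G,dV)$. ∎

**Proof of Corollary 1.** We first check that $X_{t_j}\to X_0$. Fix $x\in X_0$. In generic linear coordinates, every coordinate projection $\mathrm{pr}_I:X_0\to\mathbb C^n$ is finite at $x$. Then the maps $(\mathrm{pr}_I,\Pi)$ are finite at $x$, so their fibres near $x$ have bounded cardinality. Hence the volumes of the $X_t$ are uniformly bounded near $x$.

By flatness, $\Pi$ is a submersion at the regular points of its fibres. Every weak limit of $[X_{t_j}]$ is therefore a closed positive current of bidimension $(n,n)$ equal to $[X_0]$ outside $X_{0,\rm sing}$. It equals $[X_0]$ everywhere by the support theorem [De, §III.2].

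In submersion coordinates $(z,t)$, write $\Delta=\sum d_l\operatorname{div}(f_l)$. Then
$$\mu_t=e^{-\phi(z,t)}\prod_l|f_l(z,t)|^{-2d_l}\,d\Lambda(z),$$
where $\phi$ is smooth and $-dd^c\phi$ is the curvature form of the chosen metric. This form is smooth on $\mathcal X$, and $d_l\ge0$. So the $\mu_t$ have Ricci curvature bounded below.

Since $f_l(\cdot,0)\not\equiv0$, we have $\log|f_l(\cdot,t)|\to\log|f_l(\cdot,0)|$ in $L^1_{\rm loc}$. Thus $e^{-cu_j}\mu_{t_j}\to e^{-cu}\mu_0$ as volume forms. Theorem A gives the convergence statements for any open $W$ with $K\subset W\Subset\mathcal G$.

Finally, apply Theorem A(1) to the constant sequence $e^{-\lambda u}\mu_0=\rho\,dV$. By (F1), $\mu_0\ge a\,dV$ locally for some $a>0$. Hence
$$a^{p-1}e^{-p\lambda u}\mu_0\le\rho^p\,dV .$$
Covering $K$ by finitely many such neighbourhoods gives $\lambda<c_K(u)$. ∎

**Remark.** Neither the Ricci bound nor normality can be dropped from Theorem A. On $\mathbb C$, the forms $(1+j^{-2}|z|^{-2})\,d\Lambda$ converge to $d\Lambda$ but have infinite mass near $0$.

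On the cusp $\{(\tau^2,\tau^3)\}$, the forms $|\tau|^2|\tau-1/j|^{-2}d\Lambda(\tau)$ have nonnegative Ricci curvature on the regular locus and converge to $d\Lambda(\tau)$. They have infinite mass on any given neighbourhood of the origin for large $j$. Compare [Hi, Remark 1.3].

## 5. Proof of Theorem C

The idea of applying Demailly–Kollár continuity to Legendre transforms of geodesic segments comes from [DZ26]. We work directly with the corresponding envelopes. Their contact sets allow us to compare masses on different spaces.

### 5.1. Pluripotential facts

We use the following results, applied on Kähler resolutions of $X$ and $X_j$. Write $\operatorname{MA}(u)$ for the non-pluripolar product $(\theta+dd^cu)^n$. Let $\phi_\theta$ be the largest nonpositive $\theta$-psh function.

**(P1)** [DT] If $w\le0$ is $\theta$-psh, then $\mathbf 1_{\{w=0\}}\operatorname{MA}(w)=\mathbf 1_{\{w=0\}}\theta^n$. By positivity, this also equals $\mathbf 1_{\{w=0\}}|\theta^n|$. The measure $\operatorname{MA}(\phi_\theta)$ is carried by $\{\phi_\theta=0\}$.

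**(P2)** Let $u$ have minimal singularities, and let $w=P(u,0)$ be the largest $\theta$-psh function below $\min(u,0)$. Then $w$ has minimal singularities, and $\operatorname{MA}(w)$ is carried by $\{w=u\}\cup\{w=0\}$. This is [DDL, Lemma 3.7] for the pair $u,\phi_\theta$, combined with (P1).

**(P3)** [BEGZ, BBGZ] The energy $I$ is increasing, is continuous along decreasing sequences, and vanishes at $\phi_\theta$. If $u,v$ have minimal singularities, then $\int\operatorname{MA}(v)=V$ and
$$I(v)-I(u)\ge\frac1V\int(v-u)\operatorname{MA}(v).$$

**(P4)** [BEGZ] The non-pluripolar mass of a closed positive $(1,1)$-current is at most the volume of its class. Subtracting $\nu(w,E)[E]$ from $\pi^*(\theta+dd^cw)$ therefore gives
$$\int\operatorname{MA}(w)\le\operatorname{vol}\big(\pi^*\theta-\nu(w,E)E\big).$$

**(P5)** [BBJ, Appendix B], [DZ24, Theorem 2.3] If $w$ is quasi-psh on $X$ and $0<\lambda<\inf_EA(E)/\nu(w,E)$, then $e^{-\lambda w}\in L^1(\mu)$.

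**Lemma 5.** *Let $w_j\in\operatorname{PSH}(X_j,\theta_j)$ with $\sup w_j=0$. Then a subsequence converges to some $w\in\operatorname{PSH}(X,\theta)$ with $w\le0$. Along any such subsequence,*
$$\limsup_j\int_{\{w_j=0\}}\operatorname{MA}(w_j)\le\int_X\operatorname{MA}(w). \tag{3}$$

*Proof.* Cover $X_{\rm reg}$ by countably many graph charts. After a diagonal extraction, in each chart the sequence either converges in $L^1_{\rm loc}$ or tends to $-\infty$ locally uniformly. Since $X_{\rm reg}$ is connected, the same alternative holds in all charts.

In the second case, Lemma 4(c) applied to $w_j+h_j$ on a finite cover gives $\sup w_j\to-\infty$, which is false. So the first case holds. The limit is a nonpositive $\theta$-psh function on $X_{\rm reg}$, and it extends to $X$ by normality.

For $k>0$, (P1) and Lemma 4(d) give
$$\limsup_j\int_{\{w_j=0\}}\operatorname{MA}(w_j)\le\lim_j\int_{X_j}e^{kw_j}|\theta_j^n|=\int_Xe^{kw}|\theta^n| .$$
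Let $k\to\infty$ and use (P1) on $X$. ∎

Applying (3) to $w_j=\phi_{\theta_j}$ gives $\limsup V_j\le V$. If the classes are nef, Lemma 4(d) gives $V_j=\int\theta_j^n\to\int\theta^n=V$. This proves the first sentence of Theorem C.

### 5.2. Proof of part 1

Suppose the assertion fails. Along a subsequence there are $u_j$ with $\sup u_j=0$ and $\int e^{-\lambda u_j}d\mu_j\to\infty$. By Lemma 5 we may assume $u_j\to u$. By (P5), $e^{-\lambda u}\mu$ is finite.

The forms $e^{-\lambda u_j}\mu_j$ have Ricci curvature bounded below. Apply Theorem A(2), with $\chi=1$ on a compact set containing all the $X_j$. It shows that their masses converge to a finite limit, a contradiction. ∎

### 5.3. Proof of part 2

Suppose the assertion fails. Along a subsequence there are $u_j\in\mathcal E^1(X_j,\theta_j)$ with
$$\int_{X_j}e^{-\lambda(u_j-I(u_j))}d\mu_j\to\infty. \tag{4}$$
Replacing $u_j$ by $\max(u_j,\phi_{\theta_j}-k_j)$ with $k_j$ large, we may assume that $u_j$ has minimal singularities. We may also assume that $\sup u_j=0$ and $V_j\to V_\infty\ge\beta V>0$.

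**Step 1: envelopes.** Put $l_j=1-I(u_j)\ge1$. For $s\ge0$, define
$$w_{j,s}=P(u_j+sl_j,0),\qquad m_j(s)=\frac1{V_j}\int_{\{w_{j,s}=0\}}\operatorname{MA}(w_{j,s})\in[0,1].$$
The map $s\mapsto w_{j,s}$ is increasing. It is concave, because a convex combination of candidates for two envelopes is a candidate for the intermediate one. Also $w_{j,0}=u_j$ and $\sup w_{j,s}=0$.

Let $s\ge h>0$. The difference $w_{j,s}-w_{j,s-h}$ is nonnegative. It is at least $hl_j$ on the set $\{w_{j,s}=u_j+sl_j>-\infty\}$. By (P2), this set has $\operatorname{MA}(w_{j,s})$-measure at least $V_j(1-m_j(s))$. So (P3) gives
$$I(w_{j,s})-I(w_{j,s-h})\ge hl_j\,(1-m_j(s)).$$
Sum over $s=h,2h,\dots$, and use $I(w_{j,s})\le0$ and $-I(u_j)\le l_j$. We get
$$h\sum_{k\ge1}\big(1-m_j(kh)\big)\le1. \tag{5}$$

By Lemma 5 and a diagonal extraction, we may assume that $w_{j,s}\to w_s\in\operatorname{PSH}(X,\theta)$ for every rational $s\ge0$. The limits are increasing and concave in $s$.

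**Step 2: the Lelong numbers of $w_1$.** We claim that for every $E$,
$$\nu(w_1,E)\le S(E)/\beta. \tag{6}$$
The function $g(s)=\nu(w_s,E)$ is convex and nonincreasing on the nonnegative rationals. So there is $a\ge0$ with $g(s)\ge g(1)+a-as$ for all such $s$.

Define $q(x)=1$ for $x<0$, and
$$q(x)=\min\big\{1,\ \operatorname{vol}(\pi^*\theta-xE)/V_\infty\big\}\qquad(x\ge0).$$
This function is nonincreasing. By (3) and (P4),
$$\limsup_jm_j(s)\le q(g(s))\le q(g(1)+a-as).$$
Fatou's lemma in (5) gives, for every rational $h>0$,
$$h\sum_{k\ge1}\big(1-q(g(1)+a-akh)\big)\le1 .$$
If $a=0$, this forces $q(g(1))=1$. If $a>0$, letting $h\to0$ in these Riemann sums gives $\int_0^{g(1)+a}(1-q)\,dx\le a$. In both cases,
$$g(1)\le\int_0^\infty q\,dx\le\frac V{V_\infty}S(E),$$
which proves (6).

**Step 3: conclusion.** By (6), $\inf_EA(E)/\nu(w_1,E)\ge\beta\delta>\lambda$. So $e^{-\lambda w_1}\in L^1(\mu)$ by (P5). Theorem A(2) shows that $\int e^{-\lambda w_{j,1}}d\mu_j$ is bounded for large $j$. But
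$$w_{j,1}\le u_j+l_j=u_j-I(u_j)+1,$$
and this contradicts (4). ∎
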